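\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{notation}{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Wc}{\mathcal{W}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Sharp uniqueness classes for forced Navier--Stokes]
{The sharp Besov uniqueness classes for the forced Navier--Stokes equations}
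\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Without external force, Leray solutions of the three-dimensional Navier--Stokes equations are unique in the critical class $L^{\frac{2}{1-r}}([0,T],B_\infty^{-r,\infty})$. This was proved by Chen, Miao and Zhang for $r<\frac12$, and by May for $\frac12\le r<1$ and for the endpoint class $C([0,T],B_\infty^{-1,\infty})$. We settle the problem for forces in $L^1([0,T],L^2)$ and all $0<r\le1$. Uniqueness within the class holds if and only if $r<\frac12$. Weak--strong uniqueness fails for every $r$. In particular, two Leray--Hopf solutions with the same force can separate from rest while both are arbitrarily small in a subcritical Besov space.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

This paper concerns the Navier--Stokes system in $\R^3$ with an external force $f$,
\begin{equation}
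\partial_tu-\Delta u+\dv(u\otimes u)+\nabla p=f,\qquad \dv u=0,\qquad u(0)=u_0, \tag{NS}
\end{equation}
whose unknowns are the velocity $u$ and the pressure $p$. We use the following solutions, which go back to J. Leray \cite{Ler}.

\begin{definition}
Let $u_0\in L^2$ be divergence free and let $f\in L^1([0,T],L^2)$. A Leray weak solution of (NS) is a distributional solution in
\[
\Lc_T=L^\infty([0,T],L^2)\cap L^2([0,T],H^1)
\]
which is weakly continuous in $L^2$ and equals $u_0$ at $t=0$. It is a Leray--Hopf solution if moreover, for all $t\in[0,T]$,
\begin{equation}\label{energy}
\|u(t)\|_2^2+2\int_0^t\|\nabla u\|_2^2\,ds\le\|u_0\|_2^2+2\int_0^t\langle f,u\rangle\,ds .
\end{equation}
\end{definition}

Uniqueness criteria are of two kinds. A \emph{weak--strong} criterion puts a hypothesis on one solution and compares it with every Leray--Hopf solution. The classical example is the condition $u\in L^p_tL^q_x$, $\frac2p+\frac3q=1$, $q>3$, of G. Prodi \cite{Pro} and J. Serrin \cite{Ser}. It was extended by I. Gallagher and F. Planchon \cite{GP} and by P. Germain \cite{Ger}. These results rest on a bound for the trilinear term in the energy balance of the difference of two solutions, so the force plays no part in them. A criterion of the second kind puts a hypothesis on both solutions. Such criteria reach the following larger scale of critical spaces.

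\begin{notation}
For $0<r<1$ we put $\Pc_{r,T}=L^{\frac2{1-r}}([0,T],B_\infty^{-r,\infty})$. We also put $\Pc_{1,T}=C([0,T],B_\infty^{-1,\infty})$.
\end{notation}

\begin{theorem}[\cite{CMZ}, \cite{May}]\label{Th0}
Let $f=0$ and $r_1,r_2\in\,]0,1]$. Two Leray weak solutions $u_1\in\Pc_{r_1,T}$ and $u_2\in\Pc_{r_2,T}$ with the same initial value are equal.
\end{theorem}

Q. Chen, C. Miao and Z. Zhang proved this for $r_1+r_2<1$, which means $r<\frac12$ for a single class. They asked whether the restriction is needed \cite[Remark 1.7]{CMZ}. R. May \cite{May} removed it by showing that each solution is smooth and satisfies $\sqrt t\|u(t)\|_\infty\to0$. That argument uses $f=0$. So do the weak--strong theorems of T. Barker \cite{Bar} and P. G. Lemari\'e-Rieusset \cite{Lem22} in spaces of negative regularity.

In the other direction, D. Albritton, E. Bru\'e and M. Colombo \cite{ABC} proved that Leray--Hopf solutions with a force in $L^1_tL^2_x$ need not be unique; see also \cite{MS}. For $f=0$, examples have been given in \cite{HWY} and \cite{HQSZ}. All these constructions use an unstable flow whose critical size stays bounded below as $t\to0$, and they give no example inside the classes $\Pc_{r,T}$. The examples in critical spaces of \cite{CP,Fuj,CH,CLY} concern mild or smooth solutions rather than Leray--Hopf solutions.

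We determine exactly which of the classes $\Pc_{r,T}$ are uniqueness classes for (NS), in each of the two senses. The first result says that the Prodi--Serrin theorem extends to none of them.

\begin{theorem}\label{Th1}
There exist $T>0$, a force $f\in L^1([0,T],L^2)$ and two Leray--Hopf solutions $u_1,u_2$ of (NS) with $u_0=0$ such that $u_1(t)\ne u_2(t)$ for $0<t\le T$ and
\[
u_1\in\Pc_{r,T}\quad\text{for every }r\in\,]0,1].
\]
Moreover $\sqrt t\,\|u_1(t)\|_\infty\le C|\log t|^{C}$ for some constant $C$.
\end{theorem}

The second result says that, with a force, uniqueness fails in the whole range of exponents added by May, even when both solutions lie in the class.

\begin{theorem}\label{Th2}
There exist $T>0$, a force $f\in L^1([0,T],L^2)$ and two Leray--Hopf solutions $u_1,u_2$ of (NS) with $u_0=0$, which coincide on no interval $[0,T']$, such that
\[
u_1,u_2\in\Pc_{r,T}\quad\text{for every }r\in[\tfrac12,1].
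\]
Both solutions also belong to the subcritical space $C([0,T],B_\infty^{-19/20,\infty})$.
\end{theorem}

In all the remaining cases uniqueness holds.

\begin{theorem}\label{Th3}
Let $f\in L^1([0,T],L^2)$ and let $r_1,r_2\in\,]0,1]$ satisfy $\min(r_1,r_2)<\frac12$. Two Leray weak solutions $u_1\in\Pc_{r_1,T}$ and $u_2\in\Pc_{r_2,T}$ of (NS) with the same initial value are equal.
\end{theorem}

Thus Theorem \ref{Th0} holds for all forces \emph{if and only if} $\min(r_1,r_2)<\frac12$.

\begin{remark}
The solutions in Theorems \ref{Th1} and \ref{Th2} are smooth for $t>0$ and satisfy \eqref{energy} with equality. Shortening the time interval makes the norm of $f$, and any one of the norms in the spaces listed, as small as we wish.
\end{remark}

\begin{remark}
Our forces are singular at $t=0$, as in \cite{ABC}. We make no claim about weak--strong uniqueness when $f=0$, nor about the endpoint $L^2_tB_\infty^{0,\infty}$.
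\end{remark}

\begin{remark}
Theorem \ref{Th2} uses the anisotropic kinetic alpha effect, found by U. Frisch, Z. S. She and P. L. Sulem \cite{FSS} through a formal expansion. Suppose that a force maintains a travelling wave of amplitude $a$ and frequency $\kappa\gg a$. A slow flow $v$ shifts the time frequency seen by the fluid, and this changes the mean stress of the wave by about $a^2v/\kappa$. Slow flows can then grow at the rate $(a\kappa^{-1/2})^4$. The time integral of this rate is the fourth power of the norm of the wave in $\Pc_{\frac12,T}$. The idea of obtaining non-uniqueness from a self-similar growing mode is that of \cite{JS,ABC}. The use of the pair $\bar u\pm w$ is a device of Golovkin; see \cite{DM}.
\end{remark}

\begin{remark}
In Theorem \ref{Th1}, $u_2$ is a fast vortex ring. Waves carried by the ring compensate its viscous losses. They are built as in convex integration \cite{DS,BDIS}, but no iteration is needed. The force that maintains them oscillates very rapidly in time at each fixed point, so it has little effect on a fluid which is almost at rest. That fluid is $u_1$.
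\end{remark}

Section 2 collects notation and linear estimates. Theorems \ref{Th3}, \ref{Th2} and \ref{Th1} are proved in Sections 3, 4 and 5 respectively. These three sections are independent of each other.

\section{Preliminaries}

\subsection{Notations}
Function spaces are taken on $\R^3$, and $L^p_TX$ stands for $L^p([0,T],X)$. We write $A\lesssim B$ for $A\le CB$, and
\[
a\odot b=a\otimes b+b\otimes a,\qquad \Lambda=\Lambda(t)=\log(1/t).
\]
The Leray projector is $\PP$, and $\mathrm{Sym}$ is the space of real symmetric $3\times3$ matrices. A field is called \emph{regular} if it lies in $C^\infty(]0,T],H^n)$ for every $n$. We set
\[
\Nc(u)=\partial_tu-\Delta u+\PP\dv(u\otimes u),\qquad
\D F(t)=-\int_0^te^{(t-s)\Delta}\PP\dv F(s)\,ds .
\]

\subsection{Energy estimates}

\begin{lemma}\label{L21}
Let $u$ be regular and divergence free, with $\Nc(u)=\PP f$ and $f\in L^1_TL^2$. If $\|u(t)\|_2\to0$ as $t\to0$, then $u$ is a Leray--Hopf solution with $u_0=0$, and \eqref{energy} is an equality.
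\end{lemma}

\begin{proof}
Write the energy equality on $[s,t]$ and let $s\to0$.
\end{proof}

For $0<T\le\infty$, let $\X_\lambda(T)$ be the space of $\mathrm{Sym}$-valued fields with finite norm
\[
\|F\|_\lambda=\Big(\int_0^Tt^{-2\lambda}\|F(t)\|_{L^2}^2\,dt\Big)^{1/2}.
\]
We use the same norm for vector fields and for functions of $t$ alone. The subscripts $2$, $4$, $q$ and $\infty$ are reserved for Lebesgue norms in $x$.

\begin{lemma}\label{L22}
If $\lambda\ge1$, $F\in\X_\lambda(T)$ and $v=\D F$, then
\[
\sup_{t}t^{-\lambda}\|v(t)\|_2+\|\nabla v\|_\lambda+\|v\|_{\lambda+\frac12}\lesssim\|F\|_\lambda .
\]
\end{lemma}

\begin{proof}
By density we may assume that $F$ vanishes near $t=0$. Multiply $\frac d{dt}\|v\|_2^2+\|\nabla v\|_2^2\le\|F\|_2^2$ by $t^{-2\lambda}$ and integrate.
\end{proof}

Without the weight, the same inequality gives
\begin{equation}\label{DL}
\|\D F\|_{\Lc_T}\lesssim\|F\|_{L^2_TL^2}\qquad(T\le1).
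\end{equation}

\subsection{Besov spaces and the Oseen kernel}
Fix a smooth radial function $\varphi$ equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $S_j=\varphi(2^{-j}D)$ and $\Delta_j=S_{j+1}-S_j$ for $j\ge0$, and $\Delta_{-1}=S_0$. The norm of $v$ in $B_q^{s,p}$ is the $\ell^p$ norm of $(2^{js}\|\Delta_jv\|_q)_{j\ge-1}$. We need three standard facts, for which see \cite{BCD,Lem02}. For $r>0$,
\begin{equation}\label{heat}
\|v\|_{B_\infty^{-r,\infty}}\simeq\sup_{0<\theta\le1}\theta^{r/2}\|e^{\theta\Delta}v\|_\infty .
\end{equation}
For $s,s'\ge0$ and $0<t\le1$,
\begin{equation}\label{smooth}
\|e^{t\Delta}\PP\dv F\|_{B_4^{s,1}}\lesssim t^{-\frac{1+s+s'}2}\|F\|_{B_4^{-s',\infty}} .
\end{equation}
Finally, the kernels of $e^{t\Delta}\PP$ and $e^{t\Delta}\PP\dv$ are bounded respectively by
\begin{equation}\label{kernel}
C(|x|+\sqrt t)^{-3}\qquad\text{and}\qquad C(|x|+\sqrt t)^{-4}.
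\end{equation}

\section{Proof of Theorem \ref{Th3}}

We estimate the difference of the two solutions in $L^4_tL^4_x$, with the help of two lemmas.

\begin{lemma}\label{L31}
Let $u\in\Lc_T\cap\Pc_{r,T}$ with $0<r\le1$, and let $\varepsilon>0$. There is $\beta\in L^2(0,T)$, $\beta\ge\varepsilon$, such that
\begin{equation}\label{split}
\|S_ju(t)\|_\infty\le\varepsilon2^j+\beta(t)\quad\text{for all }j\ge0\text{ and almost all }t.
\end{equation}
\end{lemma}

\begin{proof}
If $r<1$, apply Young's inequality to $\|S_ju\|_\infty\lesssim2^{jr}\|u\|_{B_\infty^{-r,\infty}}$. Let $r=1$. The fields $v$ with $2^{-j}\|S_jv\|_\infty\to0$ form a closed subspace of $B_\infty^{-1,\infty}$ which contains $H^1$. It contains $u(t)$ for almost all $t$, hence for all $t$. The convergence is uniform on the compact set $u([0,T])$, so a constant $\beta$ will do.
\end{proof}

The next lemma is a variant of the refined Sobolev inequality of \cite{GMO}. We prove it by Hedberg's method \cite{Hed}.

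\begin{lemma}\label{L32}
Suppose that $w$ satisfies \eqref{split} and that $w=w'+w''$ on $[0,\delta]$, with $w'\in L^4_\delta L^4$ and $w''\in\Lc_\delta$. Then, with an absolute constant,
\[
\|w\|_{L^4_\delta L^4}^2\lesssim\|w'\|_{L^4_\delta L^4}^2+\big(\varepsilon+\|\beta\|_{L^2(0,\delta)}\big)\|w''\|_{\Lc_\delta}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the maximal function in $x$. Writing $w=S_jw+(1-S_j)w'+(1-S_j)w''$, we get for every $j\ge0$
\[
|w|\lesssim\varepsilon2^j+\beta+\mathcal Mw'+2^{-j}\mathcal M\nabla w''.
\]
We optimize in $j$, using $\beta\geq\varepsilon$. Since also $|w|\le|w'|+|w''|$, we may then replace $\beta$ by $\min(\beta,|w''|)$. Hence
\[
|w|\lesssim\mathcal Mw'+(\varepsilon\,\mathcal M\nabla w'')^{1/2}+(\beta|w''|)^{1/2}.
\]
The maximal theorem in $L^4$ and in $L^2$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th3}]
We may assume that $r=r_1<\frac12$. Put $u=u_1$ and $w=u_2-u_1$. Then
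\[
w=\D(w\otimes w)+\D(u\odot w).
\]
By Lemma \ref{L31}, $w$ satisfies \eqref{split} for any $\varepsilon>0$ and a suitable $\beta$. Lemma \ref{L32} with $w'=0$ shows that $a=\|w\|_{L^4_\delta L^4}$ is finite. Here $\delta\le\min(1,T)$, and the constants below depend only on $r$.

Put $m(t)=\|u(t)\|_{B_\infty^{-r,\infty}}$ and $\mu=\|m\|_{L^{2/(1-r)}(0,\delta)}$. Bony's decomposition gives $u\odot w=\Pi_1w+\Pi_2w$, where
\[
\Pi_1v=\sum_{j\ge-1}S_{j+4}u\odot\Delta_jv,\qquad \Pi_2v=\sum_{j\ge3}\Delta_ju\odot S_{j-3}v .
\]
The terms of $\Pi_2v$ have their spectrum in dyadic annuli. Therefore
\begin{equation}\label{para}
\|\Pi_1v\|_q\lesssim m\|v\|_{B_q^{r,1}}\quad(q=2,4),\qquad \|\Pi_2v\|_{B_4^{-r,\infty}}\lesssim m\|v\|_4 .
\end{equation}
Let $s,s'\in\{0,r\}$. The exponent $\frac{1+s+s'}2$ in \eqref{smooth} is less than $1$ because $r<\frac12$. By the Hardy--Littlewood--Sobolev inequality in time, $\D$ is bounded from $L_\delta^{4/(3-2s')}B_4^{-s',\infty}$ to
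\[
Y=L^4_\delta B_4^{0,1}\cap L_\delta^{4/(1+2r)}B_4^{r,1}.
\]
With \eqref{para} and H\"older's inequality, this gives
\[
\|\D\Pi_1v\|_Y\lesssim\mu\|v\|_Y,\qquad\|\D\Pi_2w\|_Y\lesssim\mu a .
\]
From \eqref{DL}, \eqref{para} and $\|v\|_{B_2^{r,1}}\lesssim\|v\|_2^{1-r}\|v\|_{H^1}^r$ we also have
\[
\|\D\Pi_1v\|_{\Lc_\delta}\lesssim\mu\|v\|_{\Lc_\delta},\qquad\|\D(w\otimes w)\|_{\Lc_\delta}\lesssim a^2 .
\]
For small $\delta$, the operator $\D\Pi_1$ has norm at most $\frac12$ on $Y$ and on $\Lc_\delta$, hence on $Y+\Lc_\delta$. Consequently $w=w'+w''$, where
\[
w'=(I-\D\Pi_1)^{-1}\D\Pi_2w,\qquad w''=(I-\D\Pi_1)^{-1}\D(w\otimes w)
\]
satisfy $\|w'\|_Y\lesssim\mu a$ and $\|w''\|_{\Lc_\delta}\lesssim a^2$. Lemma \ref{L32} now yields
\[
a^2\lesssim\big(\mu^2+\varepsilon+\|\beta\|_{L^2(0,\delta)}\big)a^2 .
\]
Taking first $\varepsilon$ and then $\delta$ small, we find $w=0$ on $[0,\delta]$. The argument can be restarted at any time at which $w$ vanishes. As $w$ is weakly continuous, $w=0$ on $[0,T]$.
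\end{proof}

\section{Proof of Theorem \ref{Th2}}

We construct a small oscillating field $\bar u$ for which the linearized equation $w=\D(\bar u\odot w)$ has a nonzero solution. On slowly varying fields $v$, the oscillations will act through a mean stress
\begin{equation}\label{sigma}
\begin{gathered}
\sigma(v)(t,x)=t^{-1/2}\alpha(x/\sqrt t)[v(t,x)],\\
\alpha(y)[v]=-\frac12\sum_{m=1}^M\epsilon_m\beta_m(y)^2(v\cdot\xi_m)\,\zeta_m\otimes\zeta_m .
\end{gathered}
\end{equation}
Here $\epsilon_m=\pm1$, the unit vectors $\xi_m$ and $\zeta_m$ are orthogonal, and the $\beta_m$ are real smooth functions with compact support in the open unit ball $B_1$. We put $\Hc F=\sigma(\D F)$. By Lemma \ref{L22}, $\Hc$ is bounded on $\X_\lambda(T)$ for $\lambda\ge1$.

The proof uses three propositions. The first gives a growing mode of the averaged equation.

\begin{proposition}\label{P41}
There exist $\alpha$ of the form \eqref{sigma} and a nonzero field $\Wc\in L^2$ such that $v_0=t^{21/2}\Wc(x/\sqrt t)$ satisfies $v_0=\D\sigma(v_0)$.
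\end{proposition}

We fix this $\alpha$. The second proposition allows us to perturb the mode.

\begin{proposition}\label{P42}
For all but finitely many $\lambda\ge2$, the operator $I-\Hc$ is invertible on $\X_\lambda(\infty)$.
\end{proposition}

The third justifies the averaging. The decimal exponents in it are exact numbers, and we have not tried to optimize them.

\begin{proposition}\label{P43}
There exist $T_0\in\,]0,1/e[$ and a smooth divergence free field $\bar u$ on $]0,T_0]\times\R^3$, supported in $|x|\le\sqrt t$, with the following properties.
\begin{enumerate}
\item[1)] $\|\nabla^n\bar u\|_\infty\le C_nt^{-0.54-0.58n}$ and $\|\partial_t\bar u\|_\infty\lesssim t^{-1.7}$. For $\frac12\le r<1$,
\begin{equation}\label{besov}
\|\bar u(t)\|_{B_\infty^{-r,\infty}}\le C_r\Lambda^{-1/2}\,t^{-\frac14+0.56(r-\frac12)} .
\end{equation}
\item[2)] There are linear maps $F\mapsto w_F$ and $F\mapsto\E F$, defined on $\X_1(T_0)$, such that on $]0,T_0[$
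\begin{equation}\label{conj}
w_F-\D(\bar u\odot w_F)=\D(F-\Hc F-\E F)
\end{equation}
and, for every $\lambda\ge1$,
\begin{equation}\label{gain}
\|w_F-\D F\|_{\lambda+0.53}+\|\E F\|_{\lambda+0.01}\le C_\lambda\|F\|_\lambda .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Th2}]
Let $F_0=\sigma(v_0)$ and $\lambda_0=45/4$. Then $F_0=\Hc F_0$, and $F_0\in\X_\lambda(T_0)$ for $\lambda<\lambda_0$. By Proposition \ref{P42} we can choose $\lambda\in\,]\lambda_0,\lambda_0+0.01[$ such that $I-\Hc$ is invertible on $\X_\lambda(\infty)$.

Let $T\le T_0$. By \eqref{gain}, the operator $1_{t<T}\E$ has norm $O(T^{0.01})$ on $\X_\lambda(\infty)$. The same estimate with $\lambda-0.01$ in place of $\lambda$ shows that $1_{t<T}\E F_0\in\X_\lambda(\infty)$. For small $T$, a Neumann series therefore gives $F'\in\X_\lambda(\infty)$ with
\[
(I-\Hc)F'=1_{t<T}\,\E(F_0+F').
\]
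Put $F=F_0+F'$ and $w=w_F$. Then $F-\Hc F-\E F=0$ on $]0,T[$, so \eqref{conj} gives
\begin{equation}\label{lin}
w=\D(\bar u\odot w)\quad\text{on }]0,T[ .
\end{equation}
We have $w-v_0=\D F'+(w_F-\D F)$ and $F\in\X_{\lambda-0.01}(T_0)$. Lemma \ref{L22} and \eqref{gain} thus give $\|w-v_0\|_{\lambda+1/2}<\infty$. On the other hand $\|v_0\|_{\lambda+1/2}=\infty$ on every interval $]0,T'[$, because $\lambda>\lambda_0$. Hence $w$ vanishes identically on no such interval.

We know that $\|w\|_{11}<\infty$ and $\|\nabla^n\bar u\|_\infty\le C_nt^{-1-n}$. Apply Lemma \ref{L22} to the successive derivatives of \eqref{lin}. By induction on $n\le9$ we get
\[
\|\nabla^{n+1}w\|_{10-n}<\infty,\qquad\|\nabla^nw(t)\|_2\lesssim t^{10-n},
\]
where the first norm is the weighted one. In particular $\|w(t)\|_{H^3}\lesssim t^7$. Since \eqref{lin} is a linear Stokes system with smooth coefficients for $t>0$, the field $w$ is regular.

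Now set
\[
u_1=\bar u+w,\quad u_2=\bar u-w,\quad f=\partial_t\bar u-\Delta\bar u+\dv(\bar u\otimes\bar u+w\otimes w).
\]
By \eqref{lin}, $\Nc(u_1)=\Nc(u_2)=\PP f$. The support of $\bar u(t)$ has volume $O(t^{3/2})$, so $\|f(t)\|_2\lesssim t^{-0.95}$ and $\|u_i(t)\|_2\lesssim t^{0.21}$. Lemma \ref{L21} shows that $u_1$ and $u_2$ are Leray--Hopf solutions.

For $\frac12\le r<1$, \eqref{besov} gives
\[
\|u_i(t)\|_{B_\infty^{-r,\infty}}^{2/(1-r)}\le C_r\,t^{-1}\Lambda^{-1/(1-r)},
\]
which is integrable. For $r=\frac{19}{20}$ the right side of \eqref{besov} tends to $0$ with $t$. Hence $u_i\in C([0,T],B_\infty^{-19/20,\infty})\subset\Pc_{1,T}$.
\end{proof}

\subsection{Proof of Proposition \ref{P41}}
We choose the mode first and the coefficients afterwards.

Consider the space of fields $\PP\dv S$ with $S\in C_c^\infty(B_1,\mathrm{Sym})$. Evaluation at any point $y$ maps this space onto $\R^3$. Indeed, suppose that $e\ne0$ is orthogonal to the range. Taking $S$ supported away from $y$, we find that $x\mapsto e\cdot\nabla|x-y|^{-1}$ has zero Hessian on $B_1\setminus\{y\}$, which is false. By compactness, some finite dimensional subspace is still mapped onto $\R^3$ at every $y\in\overline{B_1}$. By the parametric form of Sard's theorem, it contains a nonzero field $\Wc=\PP\dv S$ whose zeros in $B_1$ are all nondegenerate.

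We have $v_0=\PP\dv(t^{11}S(x/\sqrt t))$, and therefore
\[
v_0=\D\big(t^{10}\Sigma(x/\sqrt t)\big),\qquad\Sigma=\Delta S+\tfrac12y\cdot\nabla S-11S .
\]
Only finitely many zeros of $\Wc$ lie in the support of $\Sigma$. Adding the Hessian of a test function to $\Sigma$ does not change $\PP\dv\Sigma$. We do this in a small ball around each of these zeros, so that $\Sigma$ vanishes at every zero of $\Wc$. Near such a zero the components of $\Wc$ are local coordinates. Taylor's formula then writes $\Sigma$ as a combination of these components with smooth coefficients. Where $\Wc\ne0$ this is obviously possible too. A partition of unity gives $\Sigma=\alpha[\Wc]$, where $\alpha$ is smooth, compactly supported in $B_1$, and takes values in the linear maps from $\R^3$ to $\mathrm{Sym}$.

It remains to put $\alpha$ in the form \eqref{sigma}. The maps
\[
v\mapsto(v\cdot\xi)\,\zeta\otimes\zeta\quad(\xi\perp\zeta),\qquad v\mapsto(v\cdot\xi)I
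\]
span all the linear maps from $\R^3$ to $\mathrm{Sym}$. To see this, let $\tau$ be a trilinear form, symmetric in its last two variables, which is orthogonal to them. The quadratic vector field $\zeta\mapsto\tau(\cdot,\zeta,\zeta)$ is everywhere parallel to $\zeta$, so it equals $l(\zeta)\zeta$ with $l$ linear. Then $0=\sum_i\tau(\cdot,e_i,e_i)=\sum_il(e_i)e_i$, whence $\tau=0$.

We expand $\alpha$ in a basis made of such maps and discard the multiples of $I$, which $\PP\dv$ annihilates. Each remaining coefficient $a$ is a difference of squares, $a=(\frac{\chi+a}2)^2-(\frac{\chi-a}2)^2$, where $\chi\in C_c^\infty(B_1)$ equals $1$ on the support of $a$. This gives \eqref{sigma}.\qed

\subsection{Proof of Proposition \ref{P42}}
The substitution
\[
F(t,x)=t^{\lambda-5/4}G(\log t,x/\sqrt t)
\]
is an isometry from $\X_\lambda(\infty)$ onto $L^2(\R,L^2)$. After a Fourier transform in $\log t$, the operator $\Hc$ becomes multiplication by $K(z)$ on the line $\re z=\lambda-\frac54$, where
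\[
K(z)=\int_0^1s^zk(s)\,ds,\qquad k(s)S=-\alpha\big[e^{(1-s)\Delta}\PP\dv\big(S(\cdot/\sqrt s)\big)\big].
\]
For $0<s<1$ the operator $k(s)$ is compact on $L^2$, because $\alpha$ has compact support. Its norm is $O(s^{3/4}(1-s)^{-1/2})$. It is norm continuous in $s$, since its adjoint is a norm continuous family of compact operators followed by a strongly continuous family of dilations.

Hence $K$ is a holomorphic family of compact operators for $\re z>-1$. By the Riemann--Lebesgue lemma, $\|K(z)\|\to0$ as $|z|\to\infty$ with $\re z\ge0$. The analytic Fredholm theorem shows that $I-K(z)$ is invertible in this half-plane except at finitely many points. On a vertical line avoiding these points the inverse is uniformly bounded. Plancherel's theorem ends the proof.\qed

\subsection{Proof of Proposition \ref{P43}}

\subsubsection{The oscillating field}
Extend $(\epsilon_m,\beta_m,\xi_m,\zeta_m)$ to an $M$-periodic sequence indexed by $j\ge1$, and put $\kappa_j=4^j$. Take a nonzero $\phi\in C_c^\infty(]0.56,0.58[)$, $\phi\geq0$, and define
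\[
\theta_j(t)=\phi\Big(\frac{\log\kappa_j}\Lambda\Big)\Big(\sum_{l\equiv j\ (\mathrm{mod}\ M)}\phi\Big(\frac{\log\kappa_l}\Lambda\Big)^2\Big)^{-1/2}.
\]
For $t\le T_0$ with $T_0$ small, the sum is comparable to $\Lambda$. Thus $|\theta_j|\lesssim\Lambda^{-1/2}$ and $|\theta_j'|\lesssim1/t$. The $\theta_j^2$ add up to $1$ over each residue class modulo $M$. The function $\theta_j$ is supported in
\[
I_j=\{t\le T_0:\ t^{-0.56}\le\kappa_j\le t^{-0.58}\}.
\]
Set
\begin{gather*}
\Phi_j=\kappa_j\xi_j\cdot x+\epsilon_j\kappa_j^2t,\qquad a_j=\kappa_j^{1/2}t^{-1/4}\theta_j(t)\beta_j(x/\sqrt t),\\
\bar u_j=\curl\big(\kappa_j^{-1}a_j\,\zeta_j\times\xi_j\sin\Phi_j\big),\qquad
\bar u=\sum_j\bar u_j,\qquad u_p=\sum_ja_j\zeta_j\cos\Phi_j .
\end{gather*}
These sums are locally finite for $t>0$. Summing geometric series, we obtain the bounds on $\nabla^n\bar u$ and $\partial_t\bar u$, as well as
\begin{equation}\label{up}
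\|\bar u-u_p\|_\infty\lesssim t^{-0.47}.
\end{equation}
Let $A_j=\kappa_j^{1/2}t^{-1/4}|\theta_j|$. Since $\bar u_j$ is the curl of a field of size $A_j/\kappa_j$ and has a gradient of size $A_j\kappa_j$,
\[
\|\Delta_n\bar u_j\|_\infty\lesssim A_j\min(2^n/\kappa_j,\ \kappa_j/2^n).
\]
For $\frac12\le r<1$ it follows that $\|\bar u\|_{B_\infty^{-r,\infty}}\le C_r\sup_j\kappa_j^{-r}A_j$, which gives \eqref{besov}.

\subsubsection{Oscillating sources}
Put $\mu(t)=t^{-0.55}$.

\begin{lemma}\label{L41}
Let $\lambda\ge0$ and $k\in\R^3$. Suppose that $g(t)$ vanishes unless $\frac12t^{-0.56}\le|k|\le2t^{-0.58}$, and that $\|\nabla^ng(t)\|_2\le C_n\mu(t)^n\Gamma(t)$ for all $n\ge0$. Then, on $]0,T_0[$,
\[
\Big\|\int_0^te^{(t-s)\Delta}\big(e^{ik\cdot x}g(s)\big)ds\Big\|_\lambda\lesssim|k|^{-2}\|\Gamma\|_\lambda .
\]
\end{lemma}

\begin{proof}
On the frequencies larger than $|k|/2$, the heat semigroup is bounded by $e^{-|k|^2(t-s)/4}$. As the weight $t^{-\lambda}$ is nonincreasing, Young's inequality in time gives the bound for this part. The remaining part of $e^{ik\cdot x}g$ has $L^2$ norm at most $C_n(2\mu/|k|)^n\Gamma\lesssim t^{n/100}\Gamma$. For $n=116$ this is $O(|k|^{-2}\Gamma)$, and we apply Young's inequality with the kernel $1_{[0,1]}$.
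\end{proof}

\subsubsection{The correctors}
Let $F\in\X_\lambda(T_0)$, and put
\[
v=\D F,\qquad v_*=\varphi(D/\mu)v,\qquad\gamma(t)=\|F\|_2+\|\nabla v\|_2+t^{-1/2}\|v\|_2 .
\]
By Lemma \ref{L22}, $\|\gamma\|_\lambda\lesssim\|F\|_\lambda$. We have
\begin{equation}\label{vstar}
\|v-v_*\|_2\lesssim t^{0.55}\gamma .
\end{equation}
The equation of $v$ gives $\|\partial_tv_*\|_2\lesssim\mu\gamma$. Hence, for $n\ge0$,
\begin{equation}\label{av}
\|\nabla^{n+1}(a_jv_*)\|_2+\mu^{-1}\|\nabla^n\partial_t(a_jv_*)\|_2\le C_n\mu^n\kappa_j^{1/2}t^{-1/4}\gamma\,1_{I_j}.
\end{equation}

Let $G_1=u_p\odot v_*=\re\sum_je^{i\Phi_j}H_j$, where $H_j=a_j\zeta_j\odot v_*$. We approximate $\D G_1$ by
\[
c=\re\sum_jc_j,\qquad c_j=-\frac{i+\epsilon_j}{2\kappa_j}\,a_j(v_*\cdot\xi_j)\zeta_j\,e^{i\Phi_j}.
\]
The symbol $P(k)$ of $\PP\dv$ is homogeneous of degree one and smooth for $k\neq0$, so it is Lipschitz. We have
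\[
\PP\dv(e^{i\Phi_j}H_j)=e^{i\Phi_j}P(\kappa_j\xi_j+D)H_j,\qquad P(\kappa_j\xi_j)H_j=i\kappa_ja_j(v_*\cdot\xi_j)\zeta_j .
\]
Moreover $(\partial_t-\Delta)e^{i\Phi_j}=\kappa_j^2(1+i\epsilon_j)e^{i\Phi_j}$ and $(1+i\epsilon_j)(i+\epsilon_j)=2i$. The leading terms therefore cancel in
\[
(\partial_t-\Delta)c_j+\PP\dv(e^{i\Phi_j}H_j)=e^{i\Phi_j}g_j .
\]
By \eqref{av} and $\mu\le\kappa_j$, the field $g_j$ satisfies the hypothesis of Lemma \ref{L41} with $\Gamma=\kappa_j^{1/2}t^{-1/4}\gamma1_{I_j}$. Also $c_j$ vanishes near $t=0$. On $I_j$ we have $t\le\kappa_j^{-1}$ and
\[
\kappa_j^{-3/2}t^{-1/4}\le t^{0.59}\le t^{0.55}\kappa_j^{-0.04}.
\]
We can thus sum over $j$, and we obtain
\begin{equation}\label{e1}
\|\D G_1-c\|_{\lambda+0.55}\lesssim\|F\|_\lambda,\qquad\|c\|_{\lambda+0.53}\lesssim\|F\|_\lambda .
\end{equation}
The second bound comes directly from the definition of $c$.

Next we expand $u_p\odot c$. Its non-oscillating part is
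\[
-\frac12\sum_j\epsilon_j\frac{a_j^2}{\kappa_j}(v_*\cdot\xi_j)\,\zeta_j\otimes\zeta_j=\sigma(v_*).
\]
The rest, $G_2=u_p\odot c-\sigma(v_*)$, is a sum of terms $e^{i(\pm\Phi_j\pm\Phi_l)}H$. The space frequency $k$ of such a term has length between $\frac34\max(\kappa_j,\kappa_l)$ and $2\max(\kappa_j,\kappa_l)$, and
\[
\|\nabla^nH\|_2\le C_n\mu^n(\kappa_j/\kappa_l)^{1/2}\gamma\,1_{I_j\cap I_l}.
\]
Applying $\PP\dv$ costs a factor $|k|$, while Lemma \ref{L41} gains $|k|^{-2}$. On $I_j\cap I_l$,
\[
|k|^{-1}(\kappa_j/\kappa_l)^{1/2}\lesssim(\kappa_j\kappa_l)^{-1/2}\le t^{0.56}\le t^{0.55}(\kappa_j\kappa_l)^{-0.005}.
\]
Summing over $j$ and $l$, we get
\begin{equation}\label{e2}
\|\D G_2\|_{\lambda+0.55}\lesssim\|F\|_\lambda .
\end{equation}

Finally, define $w_F=\D(F+G_1+G_2)$ and $e=w_F-v_*-c$. By \eqref{vstar}, \eqref{e1} and \eqref{e2}, $\|e\|_{\lambda+0.55}\lesssim\|F\|_\lambda$. Expanding the product gives
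\[
\bar u\odot w_F=G_1+G_2+\Hc F+\E F,
\]
where
\[
\E F=\sigma(v_*-v)+(\bar u-u_p)\odot(v_*+c)+\bar u\odot e .
\]
This proves \eqref{conj}. The bound \eqref{gain} follows from the preceding estimates, \eqref{up} and $\|\bar u\|_\infty\lesssim t^{-0.54}$.\qed

\section{Proof of Theorem \ref{Th1}}

The vortex ring has Reynolds number $N$, size $\ell$ and centre $Xe_3$. For small $t>0$ we put
\begin{gather*}
N=t^{-1/10},\qquad\rho=\Lambda^{-8},\qquad\ell=\sqrt{\rho t},\\
X(t)=\int_0^t\frac N\ell\,ds,\qquad y=\frac{x-X(t)e_3}{\ell(t)} .
\end{gather*}
Given a closed ball $B$ centred at the origin, we define two subsets of space-time,
\[
\T=\{y\in B\},\qquad\T'=\{y\in B,\ |y_3|\le2\rho\}.
\]
We write $a=O_*(b)$ when $|a|\le C\Lambda^Cb$ for some constant $C$. A smooth field $h$ is called \emph{admissible} if
\[
|h|\lesssim N\ell^{-3}(\rho1_\T+1_{\T'}).
\]

The first proposition gives two fields of very different sizes which need almost the same force.

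\begin{proposition}\label{P51}
There exist a ball $B$, a time $T_0>0$, regular divergence free fields $u_2$ and $V=\curl A$ on $]0,T_0]$, and an admissible $h$ such that
\[
\Nc(u_2)=\Nc(V)+\PP h .
\]
The field $A$ is supported in $\T$, with $A=O_*(N^{-1/2})$ and $V=O_*(t^{-1/2})$. Moreover
\[
\|u_2\|_\infty\gtrsim N/\ell,\qquad\|u_2\|_2\lesssim N\ell^{1/2},\qquad\|\Nc(u_2)\|_2=O_*(t^{-9/10}).
\]
\end{proposition}

The second shows that sources supported in $\T$ have a small effect, because the ring passes each point quickly.

\begin{proposition}\label{P52}
Let $h$ be admissible and let $V=O_*(t^{-1/2})$ be supported in $\T$. For $0<t\le T_0$, $\theta\ge0$ and $x\in\R^3$, put $d=|x-x'|+\sqrt{t+\theta-s}$. Then
\begin{align}
\int_0^t\!\!\int|h(s,x')|\,d^{-3}\,dx'ds&\lesssim\Lambda(t)^{-3}(t+\theta)^{-1/2},\label{tube1}\\
\int_0^t\!\!\int s^{-1/2}|V(s,x')|\,d^{-4}\,dx'ds&=O_*\big(N(t)^{-1/2}\big)(t+\theta)^{-1/2}.\label{tube2}
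\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Th1}]
Take $f=\Nc(u_2)$, which lies in $L^1_{T_0}L^2$. By Lemma \ref{L21}, $u_2$ is a Leray--Hopf solution starting from rest. We look for $u_1=V+v$, where
\begin{equation}\label{fix}
v=\int_0^te^{(t-s)\Delta}\PP h\,ds+\D(V\odot v)+\D(v\otimes v).
\end{equation}
We solve this equation in the Banach space with norm
\[
\|v\|_Z=\sup_{0<t\le T}\|v(t)\|_2+\sup_{0<t\le T,\ \theta\ge0}\Lambda(t)^3(t+\theta)^{1/2}\|e^{\theta\Delta}v(t)\|_\infty .
\]
The first term on the right of \eqref{fix} is bounded in $Z$, uniformly in $T\le T_0$. This follows from \eqref{kernel}, \eqref{tube1} and $\|h\|_2=O_*(t^{-17/20})$.

The linear term has operator norm $o(1)$ as $T\to0$. This follows from \eqref{tube2} and $\|V\odot v\|_2=O_*(t^{-1/4})\|v\|_Z$.

The bilinear term also has norm $o(1)$, because
\[
\int_0^t\frac{\Lambda(s)^{-6}\,ds}{s\sqrt{t+\theta-s}}\lesssim\frac{\Lambda(t)^{-5}}{\sqrt{t+\theta}},\qquad
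\int_0^t\frac{\Lambda(s)^{-3}\,ds}{\sqrt s\sqrt{t-s}}\lesssim\Lambda(t)^{-3}.
\]
For small $T$ the contraction principle gives a solution $v\in Z$. The same estimates show that $\|v(t)\|_2\to0$ as $t\to0$.

On each interval $[s,T]$ with $s>0$, the field $u_1$ is a mild solution of $\Nc(u_1)=f$, bounded in $L^2\cap L^\infty$, with a regular force. Hence $u_1$ is regular, and it is a Leray--Hopf solution by Lemma \ref{L21}. We have $\|u_1\|_\infty=O_*(t^{-1/2})$, whereas $\|u_2\|_\infty\gtrsim t^{-3/5}$. So $u_1(t)\ne u_2(t)$ on $]0,T]$ if $T$ is small.

Let $0<r\le1$. Interpolating between $\|V\|_\infty$ and $\|V\|_{B_\infty^{-1,\infty}}\lesssim\|A\|_\infty$, we find
\[
\|V\|_{B_\infty^{-r,\infty}}=O_*\big(t^{-\frac{1-r}2}N^{-r/2}\big).
\]
We estimate $v$ by \eqref{heat} and obtain
\[
\|u_1(t)\|_{B_\infty^{-r,\infty}}\le C_r\,t^{-\frac{1-r}2}\Lambda^{-3}.
\]
For $r<1$ the right side lies in $L^{2/(1-r)}(0,T)$. For $r=1$ it tends to $0$ with $t$. In both cases $u_1\in\Pc_{r,T}$.
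\end{proof}

\subsection{Proof of Proposition \ref{P51}}

\subsubsection{The ring}
Let $\varrho$ be the distance to the $y_3$-axis and $e_\vartheta$ the azimuthal unit vector. We use the following case of the existence theorem of L. E. Fraenkel and M. S. Berger \cite{FB}. \emph{Let $\mathsf f$ be a smooth, bounded, nondecreasing function which vanishes exactly on $]-\infty,0]$. There is a nonzero axisymmetric divergence free field $W\in L^2$ without swirl, with Stokes stream function $\psi$, whose vorticity is compactly supported and equals $\varrho\eta e_\vartheta$, where $\eta=c\,\mathsf f(\psi-\frac12\varrho^2-1)$ for some $c>0$. The function $\psi$ is even in $y_3$ and decreasing for $y_3>0$.}

Such a field is a solution of the Euler equations travelling with unit speed:
\begin{equation}\label{ring}
\PP(W\cdot\nabla W)=\partial_3W .
\end{equation}
The support of $\eta$ avoids the axis, and $\eta$ is smooth by elliptic regularity. The function $g=\int_\varrho^\infty s\,\eta(s,y_3)\,ds$ belongs to $C_c^\infty(\R^3)$, and $W=\PP(ge_3)$. We take for $B$ a ball containing the support of $g$ in its interior. A direct computation gives
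\begin{equation}\label{R}
-\Delta W=\PP\dv R,\qquad R=y_3\nabla^2g .
\end{equation}
We shall also need the lower bound
\begin{equation}\label{lower}
|W(y)|\gtrsim|y_3|\quad\text{on }B .
\end{equation}
To prove it, recall that $\phi=\psi/\varrho^2$ is the Newtonian potential of $\eta$ in $\R^4\times\R$, where $\varrho$ is the radius in $\R^4$. The radial and axial components of $W$ are $-\varrho\partial_3\phi$ and $2\phi+\varrho\partial_\varrho\phi$. Since $\phi>0$, the field $W$ does not vanish near the axis. The function $-\partial_3\phi$ is positive and superharmonic for $y_3>0$, and it is odd in $y_3$. Hopf's lemma gives $|\partial_3\phi|\gtrsim|y_3|$ on $B$, and \eqref{lower} follows.

Put $U=N\ell^{-1}W(y)=\PP(N\ell^{-1}g(y)e_3)$. We have
\[
\partial_t\big(N\ell^{-1}g(y)\big)=-N^2\ell^{-3}(\partial_3g)(y)+O\big(N\ell^{-1}t^{-1}\big)1_\T,
\]
and $N\ell^{-1}t^{-1}=\rho N\ell^{-3}$. By \eqref{ring} and \eqref{R},
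\begin{equation}\label{NU}
\Nc(U)=\PP\dv\big(N\ell^{-2}R(y)\big)+\PP h_1,\qquad h_1\text{ admissible}.
\end{equation}

\subsubsection{The waves}
There exist finitely many pairs $(\xi_m,\zeta_m)$ of orthogonal unit vectors, a constant $c_0>0$, and smooth functions $\gamma_m(e,S)$, defined for unit vectors $e$ and for $S\in\mathrm{Sym}$ near $I$, such that
\[
S=\sum_m\gamma_m(e,S)^2\,\zeta_m\otimes\zeta_m,\qquad|e\cdot\xi_m|\ge c_0\ \text{ on the support of }\gamma_m .
\]
Indeed, the tensor squares of the six vectors $(e_i\pm e_j)/\sqrt2$, $i<j$, form a basis of $\mathrm{Sym}$ in which $I$ has positive coordinates. Given $e$, rotate these vectors so that none is parallel to $e$. For each of them choose an orthogonal unit vector $\xi$ with $e\cdot\xi\ne0$. These choices work near $e$, and a quadratic partition of unity on the sphere joins them.

Let $\beta=\beta_0(y)\chi_0(y_3/\rho)$. Here $\beta_0$ is smooth, supported in $B$ and equal to $1$ on the support of $g$, while $\chi_0$ is smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. For a large constant $C_0$, put
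\[
\Gamma_m=\sqrt{2C_0}\,\beta\,\gamma_m\big(W/|W|,\,I-R/C_0\big).
\]
By \eqref{lower}, $\Gamma_m$ is smooth and $|\nabla_y^i\Gamma_m|\le C_i\rho^{-i}$. By construction,
\begin{equation}\label{dec}
\frac12\sum_m\Gamma_m^2\,\zeta_m\otimes\zeta_m=\beta^2(C_0I-R).
\end{equation}

Let $\tau(t)=\int_t^{T_0}N(\rho\ell)^{-2}ds$, and define $t_n$ by $\tau(t_n)=n$ for $n\ge0$. Take $\chi\in C_c^\infty(]-1,1[)$ with $\sum_{n\in\mathbb Z}\chi(\cdot-n)^2=1$. Let $Y_n$ solve
\[
(\partial_t+U\cdot\nabla)Y_n=0,\qquad Y_n(t_n,x)=x .
\]
On the support of $\chi(\tau-n)$ we have $|t-t_n|\lesssim\rho^2\ell^2/N$. Since $|\nabla^iU|\le C_iN\ell^{-1-i}$, on that support
\begin{equation}\label{Y}
|(\ell\nabla)^i(\nabla Y_n-I)|\le C_i\rho^2\qquad(i\ge0).
\end{equation}
Let $[n]\in\{0,1\}$ be the parity of $n$ and let $Q$ be a large constant. We set
\begin{gather*}
\kappa_{nm}=Q^{2m+[n]}\frac{\sqrt{N(t_n)}}{\ell(t_n)},\qquad\Phi_{nm}=\kappa_{nm}\,\xi_m\cdot Y_n,\qquad a_{nm}=\chi(\tau-n)\frac{\sqrt N}\ell\,\Gamma_m,\\
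b=\curl\sum_{n,m}\kappa_{nm}^{-1}a_{nm}\,\zeta_m\times\xi_m\sin\Phi_{nm},\qquad u_2=U+b .
\end{gather*}
The field $b$ is supported in $\T$ and $|b|\lesssim\sqrt N/\ell$. For small $T_0$ this gives the stated bounds on $\|u_2\|_\infty$ and $\|u_2\|_2$.

We call a \emph{phase} any function $\Psi$ of the form $\Phi_{nm}$, $2\Phi_{nm}$, or $\Phi_{nm}\pm\Phi_{n'm'}$ with $(n,m)\ne(n',m')$. Its \emph{domain} is the support of $a_{nm}$, intersected in the last case with the support of $a_{n'm'}$. On the support of $a_{nm}$, \eqref{Y} gives
\[
\tfrac12c_0\kappa_{nm}|U|\le|U\cdot\nabla\Phi_{nm}|\le2\kappa_{nm}|U| .
\]
Two different frequencies $\kappa_{nm}$ that are active at the same time differ by a factor of at least $Q/2$. We fix $Q$ large in terms of $c_0$. Then, by \eqref{lower}, every phase satisfies on its domain
\begin{equation}\label{doppler}
|\nabla\Psi|\simeq N^{1/2}\ell^{-1},\qquad|\partial_t\Psi|=|U\cdot\nabla\Psi|\gtrsim\rho N^{3/2}\ell^{-2}.
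\end{equation}
The essential point is that $|\partial_t\Psi|$ is much larger than $|\nabla\Psi|^2$.

A \emph{wave of order $k$} is a sum of terms $\re(e^{i\Psi}H)$, with a bounded number of terms at each time. Each $H$ is required to be smooth, supported in the domain of the phase $\Psi$, and to satisfy uniformly
\begin{equation}\label{symb}
(\ell\nabla)^i(\ell^2N^{-1}\partial_t)^jH=O_*(N^k)\quad\text{for all }i,j\ge0 .
\end{equation}
By \eqref{Y} and the transport equation, $\ell\nabla\Psi$ and $\ell^2\partial_t\Psi$ satisfy \eqref{symb} on the domain of $\Psi$, with $k=\frac12$ and $k=\frac32$ respectively.

We have $b=\re\sum e^{i\Phi_{nm}}H_{nm}$, where
\[
H_{nm}=\kappa_{nm}^{-1}\big(a_{nm}\nabla\Phi_{nm}-i\nabla a_{nm}\big)\times(\zeta_m\times\xi_m).
\]
Thus $\ell b$ is a wave of order $\frac12$. As $\partial_t+U\cdot\nabla$ annihilates the phases,
\[
\ell^3\big(\partial_tb+U\cdot\nabla b+b\cdot\nabla U-\Delta b\big)
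\]
is a wave of order $\frac32$. By \eqref{dec} and \eqref{Y}, the non-oscillating part of $b\otimes b$ is
\[
\frac12\re\sum H_{nm}\otimes\overline{H_{nm}}=N\ell^{-2}\beta^2(C_0I-R)+E,\qquad|\nabla E|\lesssim\rho N\ell^{-3}1_\T .
\]
The divergence of the oscillating part of $b\otimes b$ is $\ell^{-3}$ times a wave of order $\frac32$.

We add these contributions to \eqref{NU}. The multiple of $I$ gives a gradient, and $\dv E$ is admissible. The field $\dv(N\ell^{-2}(1-\beta^2)R)$ is admissible too, since it is supported in $\T'$ and $|R|\lesssim|y_3|$. Therefore
\begin{equation}\label{Nu2}
\Nc(u_2)=\PP(\ell^{-3}\Omega+h_2),
\end{equation}
where $\Omega$ is a wave of order $\frac32$ and $h_2$ is admissible. In particular $\|\Nc(u_2)\|_2=O_*(N^{3/2}\ell^{-3/2})=O_*(t^{-9/10})$.

\subsubsection{The response of a fluid at rest}
For a term $e^{i\Psi}H$ of a wave of order $k$, put
\[
A'=e^{i\Psi}\frac{\nabla\Psi\times H}{\ell^3|\nabla\Psi|^2\,\partial_t\Psi},\qquad q=e^{i\Psi}\frac{\nabla\Psi\cdot H}{i\ell^3|\nabla\Psi|^2}.
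\]
By \eqref{doppler}, $A'$ has order $k-2$. In $\partial_t\curl A'+\nabla q$, the terms in which all the derivatives fall on the exponential add up to $\ell^{-3}e^{i\Psi}H$. The other terms, and $\Delta\curl A'$, are $\ell^{-3}$ times terms of order $k-\frac12$. Thus
\[
\ell^{-3}e^{i\Psi}H=(\partial_t-\Delta)\curl A'+\nabla q+\ell^{-3}e^{i\Psi}H',
\]
where $H'$ has order $k-\frac12$.

We apply this to $\Omega$, and once more to the remainder. We obtain a wave $A$ of order $-\frac12$ and a wave $\Omega'$ of order $\frac12$ such that, with $V=\curl A$,
\[
\PP(\ell^{-3}\Omega)=(\partial_t-\Delta)V+\PP(\ell^{-3}\Omega').
\]
The field $\ell V$ is a wave of order $0$. Hence both $\ell^{-3}\Omega'$ and $\dv(V\otimes V)$ are $O_*(N^{1/2}\ell^{-3})1_\T$, so they are admissible. By \eqref{Nu2}, the proposition holds with $h=h_2+\ell^{-3}\Omega'-\dv(V\otimes V)$.\qed

\subsection{Proof of Proposition \ref{P52}}
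Split $]0,t]$ into the intervals $J_k=\,]2^{-k-1}t,2^{-k}t]$, $k\ge0$. On $J_k$ the functions $N,\rho,\ell$ are comparable to their values $N_k,\rho_k,\ell_k$ at $2^{-k}t$. The sources are then supported in a cylinder $\mathcal C_k$ of radius $O(\ell_k)$ around the axis. The centre moves with speed comparable to $N_k/\ell_k$. So during $J_k$ a fixed point $x'$ stays in $\T$ for a time $O(\ell_k^2/N_k)$, and in $\T'$ for a time $O(\rho_k\ell_k^2/N_k)$. It follows that
\begin{equation}\label{pass}
\int_{J_k}|h(s,x')|\,ds\lesssim\frac{\rho_k}{\ell_k},\qquad
\int_{J_k}s^{-1/2}|V(s,x')|\,ds\lesssim\frac{\Lambda(2^{-k}t)^C}{N_k}.
\end{equation}
For $\delta>0$ we also have
\begin{equation}\label{cyl}
\int_{\mathcal C_k}\frac{dx'}{(|x-x'|+\delta)^3}\lesssim\log\Big(1+\frac{\ell_k^2}{\delta^2}\Big),\qquad\int_{\R^3}\frac{dx'}{(|x-x'|+\delta)^4}\lesssim\frac1\delta .
\end{equation}

Suppose first that $k\ge1$ or $\theta\ge t$. Then $t+\theta-s\ge\frac12(t+\theta)$ on $J_k$. By \eqref{pass} and \eqref{cyl}, the contributions of $J_k$ to \eqref{tube1} and \eqref{tube2} are at most constant multiples of
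\[
\frac{\rho_k\ell_k}{t+\theta}\qquad\text{and}\qquad\frac{\Lambda(2^{-k}t)^C}{N_k\sqrt{t+\theta}} .
\]
Their sums over $k$ satisfy the required bounds.

There remains the case $k=0$, $\theta<t$. For \eqref{tube1}, put $\delta^2=\rho\ell^2/N$. Where $t-s\ge\delta^2$ we use \eqref{pass} and \eqref{cyl}. Where $t-s<\delta^2$ we use $|h|\lesssim N\ell^{-3}$ and \eqref{cyl}. The total is at most a constant multiple of
\[
\frac\rho\ell\log\Big(1+\frac N\rho\Big)+\frac N{\ell^3}\int_0^{\delta^2}\log\Big(1+\frac{\ell^2}s\Big)ds\lesssim\frac{\rho\Lambda}\ell=\frac{\Lambda^{-3}}{\sqrt t}.
\]
For \eqref{tube2} we split in the same way with $\delta^2=t/N$. The two parts are $O_*(N^{-1}\delta^{-1})$ and $O_*(t^{-1}\delta)$. Both are $O_*(N^{-1/2})\,t^{-1/2}$, which completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, Non-uniqueness of Leray solutions of the forced Navier--Stokes equations, Ann. of Math. 196 (2022) 415--455.

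\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, Fourier Analysis and Nonlinear Partial Differential Equations, Springer, 2011.

\bibitem{Bar} T. Barker, Uniqueness results for weak Leray--Hopf solutions of the Navier--Stokes system with initial values in critical spaces, J. Math. Fluid Mech. 20 (2018) 133--160.

\bibitem{BDIS} T. Buckmaster, C. De Lellis, P. Isett, L. Sz\'ekelyhidi Jr., Anomalous dissipation for $1/5$-H\"older Euler flows, Ann. of Math. 182 (2015) 127--172.

\bibitem{CMZ} Q. Chen, C. Miao, Z. Zhang, On the uniqueness of weak solutions for the 3D Navier--Stokes equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009) 2165--2180.

\bibitem{CLY} Z. Chen, S. Liu, Z. Yin, Uniqueness and non-uniqueness of smooth solutions to the incompressible Navier--Stokes equations in critical Besov spaces $\dot B^{-1}_{\infty,q}$, arXiv:2611.25612.

\bibitem{CH} A. Cheskidov, H. Hou, On non-uniqueness of mild solutions and stationary singular solutions to the Navier--Stokes equations, arXiv:2603.03666.

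\bibitem{CP} M. P. Coiculescu, S. Palasek, Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data, arXiv:2503.14699.

\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., Dissipative continuous Euler flows, Invent. Math. 193 (2013) 377--407.

\bibitem{DM} M. Dolce, G. Mescolini, Self-similar instability and forced nonuniqueness: an application to the 2D Euler equations, preprint, 2024.

\bibitem{FB} L. E. Fraenkel, M. S. Berger, A global theory of steady vortex rings in an ideal fluid, Acta Math. 132 (1974) 13--51.

\bibitem{FSS} U. Frisch, Z. S. She, P. L. Sulem, Large-scale flow driven by the anisotropic kinetic alpha effect, Physica D 28 (1987) 382--392.

\bibitem{Fuj} M. Fujii, Sharp non-uniqueness for the Navier--Stokes equations in scaling critical spaces, arXiv:2602.19846.

\bibitem{GP} I. Gallagher, F. Planchon, On global infinite energy solutions to the Navier--Stokes equations in two dimensions, Arch. Ration. Mech. Anal. 161 (2002) 307--337.

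\bibitem{GMO} P. G\'erard, Y. Meyer, F. Oru, In\'egalit\'es de Sobolev pr\'ecis\'ees, S\'eminaire \'Equations aux D\'eriv\'ees Partielles, \'Ecole polytechnique, 1996--1997.

\bibitem{Ger} P. Germain, Multipliers, paramultipliers, and weak-strong uniqueness for the Navier--Stokes equations, J. Differential Equations 226 (2006) 373--428.

\bibitem{Hed} L. I. Hedberg, On certain convolution inequalities, Proc. Amer. Math. Soc. 36 (1972) 505--510.

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations, arXiv:2611.06117.

\bibitem{HWY} T. Y. Hou, Y. Wang, C. Yang, Nonuniqueness of Leray--Hopf solutions to the unforced incompressible 3D Navier--Stokes equation, preprint, 2025.

\bibitem{JS} H. Jia, V. \v Sver\'ak, Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?, J. Funct. Anal. 268 (2015) 3734--3766.

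\bibitem{Lem02} P. G. Lemari\'e-Rieusset, Recent Developments in the Navier--Stokes Problem, Chapman \& Hall/CRC, 2002.

\bibitem{Lem22} P. G. Lemari\'e-Rieusset, A remark on weak-strong uniqueness for suitable weak solutions of the Navier--Stokes equations, Rev. Mat. Iberoam. 38 (2022) 2217--2248.

\bibitem{Ler} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, Acta Math. 63 (1934) 193--248.

\bibitem{May} R. May, Extension d'une classe d'unicit\'e pour les \'equations de Navier--Stokes, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010) 705--718. English translation: arXiv:1804.02853.

\bibitem{MS} F. Mengual, M. Solera, Sharp nonuniqueness for the forced 2D Navier--Stokes and dissipative SQG equations, arXiv:2601.00331.

\bibitem{Pro} G. Prodi, Un teorema di unicit\`a per le equazioni di Navier--Stokes, Ann. Mat. Pura Appl. 48 (1959) 173--182.

\bibitem{Ser} J. Serrin, The initial value problem for the Navier--Stokes equations, in: Nonlinear Problems, Univ. of Wisconsin Press, 1963, 69--98.

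\end{thebibliography}
\end{document}
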